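\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}
\title{Universal Zero-Error Network Codes and\\ Hitting Sets for Read-Once Determinants\\ over Every Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A zero-error universal network code fixes each coding coefficient from a local label alone, and must achieve the min-cut of every network. Ho, Jaggi, Vyetrenko and Xia built such codes from binary filters of degree exponential in the largest label $n$, and observed that the true complexity is a question about polynomial identity testing. The polynomials involved are read-once determinants. For a decade the best published black-box test for them has had size $n^{O(\log n)}$.

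We reduce this to $n^{O(\sqrt{\log n\log\log n})}$ over {\it every field}, including those of characteristic two. We construct one explicit sequence of polynomials, the $n$th having degree within this bound, on which no non-zero read-once determinant vanishes. Used as filters, these give universal, robust, distributed, zero-error convolutional codes of every rate. The main tool is a generalization of the subspace design theorem to constraints with polynomial coefficients, with a loss that is independent of the dimension. It yields a curve of polynomial degree that preserves the rank of every read-once matrix up to an additive $n/2^{\sqrt{\log n}}$. We then show how to turn such approximate guarantees into exact ones.
\end{abstract}

\section{Introduction}
Linear network coding achieves the multicast capacity of any network~\cite{ACLY,LYC,KM}, and nodes may pick their coding coefficients independently at random~\cite{HKMKE}. If no probability of failure is acceptable, one can use the deterministic algorithms of~\cite{JSC,HKM}, but these must see the whole network.

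Ho, Jaggi, Vyetrenko and Xia~\cite{HJVX} showed that one can dispense with both randomness and global knowledge. In their code {\bf C3-P0}, each local coding coefficient has a distinct integer label $i$, and is set to the filter $z^{2^i}\in\F_2(z)$. The code works for every network and survives any change of topology. However, its filters are exponentially long. They asked whether this is necessary, and pointed out that an answer would bear on polynomial identity testing (PIT).

The PIT problem in question concerns {\it read-once determinants}, {\it i.e.}, polynomials
\[
\det(A_0+x_1A_1+\dots+x_nA_n),\qquad \mathrm{rank}\,A_i\le 1\ \text{ for } i\ge1 .
\]
Besides network transfer determinants, this class contains the polynomials that encode bipartite matching and linear matroid intersection. A universal code cannot inspect the network, so what is needed is a {\it black-box} test. This is a {\it hitting set}: a list of points, chosen in advance, such that every non-zero polynomial in the class is non-zero at one of them. The isolation technique of~\cite{FGT,GT} gives hitting sets of size $n^{O(\log n)}$. It uses $\log n$ rounds, each of which costs a factor polynomial in $n$.

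In this work we lower the exponent from $\log n$ to a constant multiple of
\[
L(n)=\sqrt{\log n\,\log\log n},
\]
by a construction that is the same over all fields.\footnote{Logarithms are to base two, and $n\ge4$ throughout.} The underlying idea is to aim first for {\it nearly} full rank. We show that many rounds of rank improvement can share a single parameter. Shifting to a point of nearly full rank, and then applying only $O(\log\log n)$ rounds of isolation, removes all but a $2^{-L(n)}$ fraction of the variables.

Section~\ref{sec:design} states the technical tool, a generalized subspace design lemma. Section~\ref{sec:approx} uses it to build points of nearly full rank (Theorem~\ref{thm:approx}).

Section~\ref{sec:exact} contains two exact designs. The first assumes that $n$ is known, and gives our main result, a hitting set of size $n^{O(L(n))}$ (Theorem~\ref{thm:main}). The second needs no parameters (Theorem~\ref{thm:seq}), and gives universal zero-error network codes (Theorem~\ref{thm:code}). We do not reach polynomial complexity. Section~\ref{sec:disc} explains where the remaining loss arises.

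\subsection{Related work}
The closest results are those of Fenner, Gurjar and Thierauf~\cite{FGT} for bipartite matching, and of Gurjar and Thierauf~\cite{GT} for all read-once determinants. With the degree bound $n^{O(\log n)}$ that follows from them, {\bf C3-P0} is already known not to be optimal. We know of no published improvement on their bound. Their technique underlies recent deterministic constructions of gammoid representations~\cite{GLMPSZ} and of higher-order MDS codes~\cite{RS}. The first half of the proof of our Lemma~\ref{lem:iso} is their girth-doubling argument. Lemma~\ref{lem:init} is a standard consequence of weight splitting~\cite{Frank}, and a stronger closure property is proved in~\cite{border}.

Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT} recently placed bipartite matching and linear matroid intersection in NC (see also~\cite{KS}), using the subspace designs of Guruswami and Kopparty~\cite{GK}. Our use of subspace designs is inspired by their work. Their test replaces variables by matrices, so it does not provide scalar evaluation points or scalar coding coefficients.

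Two other ideas that we use have earlier sources. Handling non-constant coefficients in a Wronskian, by multiplying with a nearly invariant space of functions, is the method of Steinmetz~\cite{Steinmetz} for ``moving targets''. Shifting a polynomial so that a monomial of small support appears goes back to~\cite{SV,ASS}.

\section{Notation and definitions}
\subsection{Network and Code Model}
We use the model of~\cite{HJVX}. The network is a finite directed multigraph with unit-capacity edges, and we allow cycles. The $R$ message streams enter at the source on $R$ auxiliary {\it input edges}. Each edge $e$ carries a binary stream with $z$-transform $Y_e(z)$. Every edge $e'$ other than an input edge carries
\[
Y_{e'}(z)=\sum_{e:\ head(e)=tail(e')}\beta_{e,e'}(z)Y_e(z).
\]
The {\it local coding coefficients} $\beta_{e,e'}(z)\in\F_2[z]$ have distinct positive integer {\it labels}. As in~\cite{HJVX}, a node can compute these from its own ID and those of its neighbors. The {\it transfer matrix} to a set of edges is the linear map over $\F_2(z)$ from the messages to the streams on those edges.

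\subsection{Pencils}
Let $\K$ be a field and $I\subseteq[n]=\{1,\dots,n\}$. A {\it pencil over $\K$ indexed by $I$} is a matrix $M(x)$ with rows $b_i+x_ic_i$, $i\in I$, where the $b_i$ and $c_i$ are vectors over $\K$. Its {\it generic rank} is its rank over $\K(x)$. It is {\it regular} if it is square and $\det M\ne0$.

For $S\subseteq I$, the {\it transversal} $M_S$ has rows $c_i$ for $i\in S$ and $b_i$ for $i\notin S$. For square pencils, $\det M=\sum_S\det(M_S)\prod_{i\in S}x_i$. Applying this to submatrices shows that the generic rank of any pencil is at least the rank of each transversal.

The non-zero read-once determinants in a non-empty set of variables are exactly the determinants of regular pencils. Indeed, write $\sum_i x_iA_i=U\,\mathrm{diag}(x)V$. Then
\[
\det\big(A_0+U\,\mathrm{diag}(x)V\big)=\det\begin{pmatrix}A_0&-U\\ \mathrm{diag}(x)V&\mathrm{Id}\end{pmatrix}.
\]
The upper rows are constant and independent. Reducing the lower rows modulo their span gives a regular pencil, with the same determinant in a suitable basis. The converse is immediate.

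We use the following elementary fact twice.
\begin{itemize}
\item[(V)] If a square matrix of polynomials in a variable $u$ has corank at least $\delta$ at $u=\alpha$, then $(u-\alpha)^\delta$ divides its determinant.
\end{itemize}

\subsection{Degree of a subspace}
Let $s$ be an indeterminate, and let $X\subseteq\K(s)^I$ be a subspace. Take the maximal minors of a basis of $X$, and scale them by a common factor to coprime polynomials. Their largest degree is the {\it degree} $\deg X$. This is the overall constraint length of $X$ as a convolutional code. We set $\deg\{0\}=0$. The first two facts below are classical~\cite{Forney}.
\begin{itemize}
\item[(D1)] $\deg X=\deg X^\perp$.
\item[(D2)] $\deg X$ is the minimum, over bases of $X$ consisting of polynomial vectors, of the sum of their degrees.
\item[(D3)] The polynomial vectors in $X$ of degree less than $d$ form a $\K$-space of dimension between $d\dim X-\deg X$ and $d\dim X$.
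\end{itemize}
The lower bound in (D3) follows from (D2). The upper bound holds because some $\dim X$ coordinates determine all the others.

\section{A Generalized Subspace Design Lemma}\label{sec:design}
Let $\gamma\in\K$ be non-zero and of infinite multiplicative order. For an integer $N$, define the pairwise coprime polynomials
\begin{equation}\label{eq:w}
w_i(s)=\prod_{j=0}^{N-1}(s-\gamma^{iN+j}),\qquad i\in[n].
\end{equation}
Consider a polynomial vector $e$ of degree less than $d$, with $w_i\mid e_i$ for all $i$, that lies in a $k$-dimensional subspace defined over $\K$. For $N\gg k$, the subspace design theorem~\cite{GK} says that $e$ has at most about $kd/N$ non-zero coordinates. We need such a statement for subspaces that themselves depend on $s$.

\begin{lemma}\label{lem:design}
Let $G\subseteq I\subseteq[n]$, let $X\subseteq\K(s)^I$ be a subspace, and let $W\subseteq X$ be a $\K$-space of polynomial vectors of degree less than $d$. Suppose that for each $i\in G$ there is a non-zero $g_i\in\K[s]$ of degree at most $\Delta$ such that $w_i\mid g_ie_i$ for all $e\in W$. Let $E>\Delta$ and $J\ge1$ be integers with $J+n<N$. Then there is a set $I'\subseteq I$ such that:
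\begin{itemize}
\item[(a)] the vectors of $W$ supported on $I'$ have $\K$-codimension at most $d|I|E/J$ in $W$;
\item[(b)] $|I'\cap G|\,(E-\Delta)(N-J-n)\le(E\dim X+\deg X)(d+E)$.
\end{itemize}
\end{lemma}
\pf See the Appendix.\epf

\noindent{\bf Note:} Applying the Wronskian method to one vector at a time needs $N\gg\deg X$, which would cost a factor polynomial in $n$ at every use. Lemma~\ref{lem:design} treats all of $W$ at once and discards a small part of it. In return it is effective when $N$ is large only compared with $n$ and with the {\it average} degree $\deg X/\dim X$, up to powers of $|I|/\dim X$.

\section{Approximate designs}\label{sec:approx}
Call a point $a\in\K(s)^n$ {\it $\lambda$-faithful} if, for every $I\subseteq[n]$ and every pencil $M$ over $\K$ indexed by $I$,
\[
\mathrm{rank}\,M(a)\ \ge\ (\text{generic rank of }M)-|I|/\lambda .
\]
It suffices to check regular pencils, since one may pass to a maximal non-singular submatrix. Every point is $1$-faithful. We say that $a$ has {\it degree at most $D$} if each coordinate is a ratio of polynomials of degree at most $D$.

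The next lemma improves $\lambda$ by a constant factor. The degree is multiplied by a factor that depends on $\lambda$ but not on $n$.

\begin{lemma}\label{lem:step}
Let $\lambda\ge1$, and let $a$ be $\lambda$-faithful of degree at most $D$, for an integer $D\ge n$. Put $\ell=\lceil\lambda\rceil$ and $N=10^{10}\ell^2D$, and define $w_i$ by (\ref{eq:w}). Then the point
\[
a_i'=a_i+s^{2000\ell N}/w_i(s),\qquad i\in[n],
\]
is $1.009\lambda$-faithful and has degree at most $10^{14}\ell^3D$.
\end{lemma}
\pf The degree is at most $D+2000\ell N$, which is within the stated bound. Fix a regular pencil $M$ indexed by a non-empty set $I$. Put $\nu=|I|$, $k=\nu/\lambda$ and $y_i=1/w_i$. We use the parameters
\[
\Delta=100\ell D,\qquad E=100\Delta,\qquad J=1000\ell E,\qquad\text{so that } N=1000J .
\]
Let $\theta$ be a new indeterminate. Steps 1--3 show that $M(a+\theta y)$ has corank at most $0.99k$. Step 4 substitutes for $\theta$.

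{\it Step 1: the kernels of $M(a)$.} Let $Q\subseteq\K(s)^I$ be the left kernel of $M(a)$. Let $P\subseteq\K(s)^I$ be the image of its right kernel under $\xi\mapsto(c_i\xi)_{i\in I}$. For a kernel vector $\xi$, the equation $c_i\xi=0$ implies $b_i\xi=0$. Since $M$ is regular, the map is therefore injective on the kernel. So $P$ and $Q$ have the same dimension $\kappa$.

For $A\subseteq I$, let $P_A$ and $Q_A$ be the subspaces of vectors supported on $A$. We claim that
\begin{equation}\label{eq:local}
\dim P_A,\ \dim Q_A\le|A|/\lambda,\qquad \deg P_A,\ \deg Q_A\le|A|D .
\end{equation}
The rows in $A$ form a pencil of full generic row rank, and $Q_A$ is its left kernel at $a$. Now restrict these rows to the subspace $\{\xi: b_i\xi=c_i\xi=0\text{ for all }i\notin A\}$, which is defined over $\K$. This gives a pencil of full generic column rank, and $P_A$ is the image of its right kernel at $a$ under an injective map with constant coefficients. Faithfulness gives both dimension bounds.

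Every minor of either pencil at $a$, multiplied by the denominators of the $a_i$ for $i\in A$, is a polynomial of degree at most $|A|D$. So their row and column spaces have degree at most $|A|D$. The degree bounds follow from (D1) and (D2).

Consider the bilinear form $\langle q,e\rangle=\sum_i q_ie_i/w_i$ on $Q\times P$, and let $r$ be its rank. Choose bases in which $M(a)$ is an identity block bordered by zeros. The complementary diagonal block of $M(a+\theta y)$ is then $\theta$ times the matrix of this form. Looking at the lowest power of $\theta$ in a suitable minor shows that $M(a+\theta y)$ has corank at most $\kappa-r$. Suppose, for a contradiction, that $\kappa-r>0.99k$.

{\it Step 2: many vectors of low degree.} By (D2) and (\ref{eq:local}), each of $P$ and $Q$ has a polynomial basis in which at most $\nu D/\Delta\le0.01k$ vectors have degree above $\Delta$. From each basis keep $\kappa'=\kappa-\lfloor0.01k\rfloor$ vectors of degree at most $\Delta$. Let $Z$ be the $\kappa'\times\kappa'$ matrix of the form on these vectors. Its rank $r'$ is at most $r$, so $\kappa'-r'\ge0.98k$.

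We claim that the degrees of the two kernels of $Z$ sum to at most $\nu N$. This is trivial if $r'=0$. Otherwise let $w=\prod_{i\in I}w_i$. By the Cauchy--Binet formula, $w$ times any $r'\times r'$ minor of $Z$ is a polynomial of degree at most $(\nu-r')N+2r'\Delta\le\nu N$. The matrix of these polynomials has rank one. It equals $\phi\,\eta\,\zeta^{\mathsf T}$, where $\phi\in\K(s)$, and $\eta$ and $\zeta$ are the coprime vectors of minors of the column space and the row space of $Z$. The entries of $\eta\zeta^{\mathsf T}$ have no common factor, so $\phi$ is a polynomial. Hence $\deg\eta+\deg\zeta\le\nu N$, and (D1) gives the claim.

One of the two kernels thus has degree at most $\nu N/2$. From now on we use only (\ref{eq:local}), which is symmetric in $P$ and $Q$, so we may assume that it is the kernel on the side of $P$. Take its polynomial vectors of degree less than $\lceil0.7\lambda N\rceil$, and use them as coefficients on the kept basis vectors of $P$. This gives a $\K$-space $W_0\subseteq P$ of polynomial vectors of degree less than $d=\lceil0.7\lambda N\rceil+\Delta$. By (D3) and the choice of parameters,
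\[
\dim_\K W_0\ge0.98k\cdot0.7\lambda N-\nu N/2=0.186\,\nu N,\qquad d+E\le0.701\lambda N .
\]
Every $e\in W_0$ and every kept vector $q\in Q$ satisfy $\sum_iq_ie_i/w_i=0$. The $w_i$ are pairwise coprime, so $w_i\mid q_ie_i$ for all $i$. Let $G$ be the union of the supports of the kept vectors $q$. For $i\in G$, let $g_i$ be a non-zero $i$th coordinate of one of them. By (\ref{eq:local}), $|G|\ge\lambda\kappa'\ge0.98\nu$.

{\it Step 3: shrinking the support.} Put $I_0=I$. Given $W_t\subseteq P_{I_t}$, apply Lemma~\ref{lem:design} with index set $I_t$, subset $G\cap I_t$, and $X=P_{I_t}$. Let $I_{t+1}$ be the resulting set, and let $W_{t+1}$ consist of the vectors of $W_t$ supported on it. Part (b), together with (\ref{eq:local}) and $D\le10^{-4}E/\lambda$, gives
\[
|I_{t+1}\cap G|\le\frac{(1.0001E|I_t|/\lambda)(0.701\lambda N)}{(0.99E)(0.998N)}\le0.71|I_t| .
\]
Hence $|I_{t+1}|\le0.71|I_t|+0.02\nu$, and so $|I_8|\le(0.71^8+0.02/0.29)\nu<0.14\nu$. By part (a), each round lowers the dimension by at most $d\nu E/J\le0.001\nu N$. Thus $\dim_\K W_8\ge0.178\nu N$. But (D3) and (\ref{eq:local}) give $\dim_\K W_8\le d|I_8|/\lambda<0.1\nu N$. This contradiction shows that $M(a+\theta y)$ has corank at most $0.99k$.

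{\it Step 4: substituting for $\theta$.} Take a non-zero minor of $M(a+\theta y)$ of maximal size, and clear the denominators of its rows. The result is a non-zero element of $\K[s,\theta]$ whose degree in $s$ is at most $\nu(D+N)\le2\nu N$. Suppose that the rank falls by $\delta$ at $\theta=s^{2000\ell N}$. By (V), this element is divisible by $(\theta-s^{2000\ell N})^\delta$. The divisor is monic in $\theta$, so the division takes place in $\K[s,\theta]$. Comparing degrees in $s$ gives $\delta\le\nu/(1000\ell)\le0.001k$. Hence $M(a')$ has corank at most $0.991k\le\nu/(1.009\lambda)$.\epf

\begin{theorem}\label{thm:approx}
For all $n$ and $\lambda\ge2$ one can compute, in time $n^{O(1)}2^{O(\log^2\lambda)}$, a vector $a$ of $n$ ratios of polynomials in $\Z[\gamma,s]$ with the following properties. The denominators are monic in $s$, and all degrees are at most $n^{O(1)}2^{O(\log^2\lambda)}$. For every field $\K$ and every non-zero $\gamma\in\K$ of infinite order, $a$ is $\lambda$-faithful.
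\end{theorem}
\pf Start with $a=0$ and $D=n$, and apply Lemma~\ref{lem:step} $O(\log\lambda)$ times. Each application multiplies $D$ by $O(\lambda^3)$. The degree of $w_i$ in $\gamma$ is $O(nN^2)$, and its integer coefficients have $O(N)$ bits.\epf

In particular, polynomial degree suffices for $\lambda=2^{\sqrt{\log n}}$.

\section{Zero-error designs}\label{sec:exact}
We now use faithful points to eliminate variables without ever making the determinant vanish. Both designs in this section rest on the following transformations.

\subsection{Pencil transformations}
For $h\in\Z^I$, give the monomial $\prod_{i\in S}x_i$ the weight $\sum_{i\in S}h_i$. The {\it initial form} $\mathrm{in}_h f$ is the sum of the terms of $f$ of least weight. A {\it basis} of a regular pencil is any subfamily of its $2|I|$ vectors $b_i,c_i$ that is a basis of the ambient space. It need not be a transversal.

We use Frank's weight-splitting theorem~\cite{Frank}. It states that if two matroids have a common basis, then any integer weight function can be written as $\omega_1+\omega_2$, with integer $\omega_1$ and $\omega_2$, so that a minimum-weight common basis is an $\omega_j$-minimum basis of the $j$th matroid for $j=1,2$.

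\begin{lemma}\label{lem:init}
Let $M$ be a regular pencil and $h\in\Z^I$. There are integers $\pi_i$ with the following property. Give $b_i$ the level $\pi_i$ and $c_i$ the level $\pi_i+h_i$, and let $V_d$ be the span of the vectors of level at most $d$. Replace each vector of level $d$ by its class in $V_d/V_{d-1}$. The resulting pencil $M^h$, with ambient space $\bigoplus_dV_d/V_{d-1}$, has determinant $\mathrm{in}_h\det M$. Every basis of $M^h$ is a basis of $M$.
\end{lemma}
\pf Take as the first matroid the linear matroid on the $2|I|$ vectors, and as the second the partition matroid with parts $\{b_i,c_i\}$. Give $b_i$ weight $0$ and $c_i$ weight $h_i$, and split this weight. Put $\pi_i=-\min(\omega_2(b_i),\omega_2(c_i))$. The level of each vector is then at least its $\omega_1$-weight, with equality on a minimum-weight common basis. That transversal is therefore a basis of minimum total level. The total level of any transversal is its weight plus $\sum_i\pi_i$. So the monomials of $\mathrm{in}_h\det M$ correspond exactly to the transversals that are bases of minimum total level.

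A basis has minimum total level if and only if it contains, among its vectors of level at most $d$, a basis of $V_d$ for every $d$. This holds if and only if its classes form a basis of $\bigoplus_dV_d/V_{d-1}$. In coordinates adapted to the $V_d$ such a basis is block triangular, so passing to classes does not change its determinant.\epf

Call $A\subseteq I$ an {\it exchange set} of a regular pencil if some basis contains $(c_i)_{i\in A}$ and some basis, possibly a different one, avoids $(b_i)_{i\in A}$. Let $\ex(M)$ be the largest size of an exchange set. The last sentence of Lemma~\ref{lem:init} gives
\begin{equation}\label{eq:mono}
\ex(M^h)\le\ex(M).
\end{equation}
The next two lemmas show that a faithful shift makes $\ex(M)$ small, and that a few initial forms then leave only $O(\ex(M))$ variables. We write $\mathbf 1$ for the all-ones weight vector.

\begin{lemma}\label{lem:shift}
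Let $M$ be a regular pencil over $\K$ indexed by $I$, and let $a$ be $\lambda$-faithful. Let $\widetilde M(x)=M(a+x)$, a pencil over $\K(s)$. Then $\ex(\widetilde M^{\mathbf 1})\le|I|/\lambda$.
\end{lemma}
\pf The vectors of $\widetilde M$ are $\tilde b_i=b_i+a_ic_i$, of level $\pi_i$, and $c_i$, of level $\pi_i+1$. Let $I_d=\{i:\pi_i=d\}$, and let
\[
C_d=\mathrm{span}\{\tilde b_i,c_i:\pi_i<d\}=\mathrm{span}\{b_i,c_i:\pi_i<d\}.
\]
Then $V_{d-1}\subseteq C_d$ and $V_d=C_d+\mathrm{span}\{\tilde b_i:i\in I_d\}$. The second expression for $C_d$ shows that it is defined over $\K$. Hence the rows of $M$ in $I_d$, taken modulo $C_d$, form a pencil $M_d$ {\it over $\K$}. Its rank at $a$ is $\dim V_d/C_d$.

Let $A$ be an exchange set of $\widetilde M^{\mathbf1}$, and put $A_d=A\cap I_d$. Some basis avoids the $\tilde b_i$ with $i\in A$, so the other vectors of level $d$ span $V_d/V_{d-1}$. Therefore the $\tilde b_i$ with $i\in I_d\setminus A_d$ span $V_d/C_d$. Some basis contains the $c_i$ with $i\in A$, so the $c_i$ with $i\in A_d$ are independent modulo $V_d$. Together these vectors form a transversal of $M_d(a+x)$ of rank $\dim V_d/C_d+|A_d|$.

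So the generic rank of $M_d$ exceeds its rank at $a$ by at least $|A_d|$. Faithfulness gives $|A_d|\le|I_d|/\lambda$. Summing over $d$ completes the proof.\epf

Let $\cF$ be the family of weight vectors $(2^i\bmod p)_{i\in[n]}$, where $p$ runs over the first $16n^5+1$ primes. Let $g$ be the least integer with $2^g\ge4\lceil\log 2n\rceil$, so that $g=O(\log\log n)$.

\begin{lemma}\label{lem:iso}
For every regular pencil $M$ indexed by $I\subseteq[n]$ there are $h^{(1)},\dots,h^{(g)}\in\cF$ such that $\mathrm{in}_{h^{(g)}}\cdots\mathrm{in}_{h^{(1)}}\det M$ depends on at most $13\,\ex(M)$ variables.
\end{lemma}
\pf Say that a directed multigraph $\cH$ with edge set $I$ {\it grades} a pencil if the ambient space is a direct sum $\bigoplus_vU_v$ over the vertices, with $b_i\in U_{tail(i)}$ and $c_i\in U_{head(i)}$. We discard isolated vertices, so there are at most $2n$ vertices. Paths and cycles may traverse edges in either direction.

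A single vertex with $|I|$ loops grades $M$. If $\cH$ grades a pencil, then the pencil produced by Lemma~\ref{lem:init} is graded by the graph $\cH^h$ in which edge $i$ runs from $(tail(i),\pi_i)$ to $(head(i),\pi_i+h_i)$. Around any cycle of $\cH^h$ the signed sum of $h$ is zero.

{\it Removing short cycles.} A non-empty signed sum of distinct powers $2^i$, $i\le n$, is non-zero and has at most $n$ prime divisors. So for any $16n^4$ such sums, some $h\in\cF$ makes all the corresponding sums $\sum\pm h_i$ non-zero. Apply this first to all sums of one or two terms. We obtain $h^{(1)}$ such that the new graph has no cycle of length at most $2$.

Suppose that $\cH$ has no cycle of length at most $m$, where $m$ is even. A path of length at most $m/2$ is then determined by its ends. A cycle of length at most $2m$ splits into four such paths, so there are at most $(2n)^4$ of these cycles. Choose $h\in\cF$ with non-zero signed sum on each. A cycle of length at most $2m$ in $\cH^h$ would project to a closed trail in $\cH$. This trail is too short to split into two cycles, so it would be a single cycle with signed sum zero, which is impossible.

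After $g$ rounds we thus have a regular pencil $M'$, graded by a graph with no cycle of length at most $2^g$. Put $r=\ex(M')$. By (\ref{eq:mono}), $r\le\ex(M)$.

{\it Counting variables.} Each monomial of $\det M'$ is an exchange set. So at most $r$ variables occur in every monomial. Let $\cH'$ be the subgraph of edges that occur in some monomials but not in all. It remains to show that $\cH'$ has at most $12r$ edges.

A transversal that is a basis has exactly $\dim U_v$ vectors in each $U_v$. Hence, if we view monomials as edge sets, in-degree minus out-degree at $v$ is the same for all of them. It follows that no vertex has degree one in $\cH'$.

For each edge $i$ of $\cH'$, we have $c_i\neq0$, and $U_{tail(i)}$ is spanned by its vectors other than $b_i$. The edges of a matching involve distinct summands, so every matching in $\cH'$ is an exchange set. The ends of a maximal matching therefore form a vertex cover $C$ of $\cH'$ with $|C|\le2r$.

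Build a multigraph on $C$ as follows. Keep the edges of $\cH'$ inside $C$. At each vertex of $\cH'$ outside $C$, of degree $\delta\ge2$, form $\lfloor\delta/2\rfloor\ge\delta/3$ disjoint pairs of edges, and replace each pair by a single edge. If $\cH'$ has more than $12r$ edges, this multigraph has more than $2|C|$ edges. Repeatedly deleting vertices of degree at most two leaves a non-empty subgraph of minimum degree at least three. Breadth-first search in it finds a cycle of length at most $2\lceil\log2n\rceil$. This gives a closed trail in $\cH'$ of length at most $4\lceil\log2n\rceil\le2^g$, a contradiction.\epf

\subsection{Weakly universal design}
Our first design assumes that the bound $n$ on the labels is known. Write $L=L(n)$, and put $\lambda=13\cdot2^{\lceil L\rceil}$ and $\rho=\lfloor(\log n)/L\rfloor+1$. Let $a(s)$ be the $\lambda$-faithful vector of Theorem~\ref{thm:approx}, with $\gamma$ equal to the indeterminate $z$.

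\medskip\noindent{\bf SI($n$) (Shift and Isolate) Design:}
\begin{itemize}
\item A {\it schedule} is a choice of $h^{(j,l)}\in\cF$ for all $j\in[\rho]$ and $l\in[g]$. Number the schedules $1,2,\dots,|\cF|^{\rho g}$.
\item For a given schedule, set $G^{(\rho+1)}=0$. Using new indeterminates $s_j$ and $t_{j,l}$, define for $j=\rho,\dots,1$
\[
G^{(j)}_i=a_i(s_j)+t_{j,0}\Big(\prod_{l=1}^gt_{j,l}^{\,h^{(j,l)}_i}\Big)G^{(j+1)}_i,\qquad i\in[n].
\]
Let $G[m]$ be the vector $G^{(1)}$ for schedule number $m$.
\item Let $\Omega$ be the product of the denominators of all the $a_i(s_j)$. With two more indeterminates $u$ and $v$, form the vector of integer polynomials
\[
\Gamma=v\,\Omega\sum_mG[m]\prod_{m'\ne m}(u-z^{m'}).
\]
\item List the indeterminates of $\Gamma$, with $z$ first, and let $D_1,D_2,\dots$ bound the degrees of $\Gamma$ in them. Replace the $k$th indeterminate by $z^{\prod_{k'<k}(nD_{k'}+1)}$. Call the resulting polynomials $p^{(n)}_1(z),\dots,p^{(n)}_n(z)$.
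\end{itemize}

\begin{theorem}\label{thm:main}
The polynomials $p^{(n)}_i\in z\Z[z]$ have degree $n^{O(L(n))}$ and can be computed in time $n^{O(L(n))}$. For every field $\F$ and every non-zero read-once determinant $f\in\F[x_1,\dots,x_n]$,
\[
f\big(p^{(n)}_1(z),\dots,p^{(n)}_n(z)\big)\ne0\quad\text{in }\F[z].
\]
Hence evaluating at $n^{O(L(n))}$ distinct values of $z$, taken from an extension if $\F$ is too small, gives a hitting set.
\end{theorem}
\pf We first show that some schedule $m$ has $f(G[m])\neq0$. Let $\K_1=\F(z)$ and $\K_{j+1}=\K_j(s_j)$. The element $z$ has infinite order in each of these fields, so $a(s_j)$ is $\lambda$-faithful for pencils over $\K_j$. Put $f_1=f$, and
\[
f_{j+1}=\mathrm{in}_{h^{(j,g)}}\cdots\mathrm{in}_{h^{(j,1)}}\,\mathrm{in}_{\mathbf1}\,f_j(a(s_j)+x).
\]
By Lemma~\ref{lem:init}, $f_j$ is a non-zero read-once determinant over $\K_j$. Suppose that it depends on $\nu\ge1$ variables, and represent it by a regular pencil indexed by those variables. By Lemmas~\ref{lem:shift} and~\ref{lem:iso} we can choose the $h^{(j,l)}$ so that $f_{j+1}$ depends on at most $13\nu/\lambda\le2^{-L}\nu$ variables. If $f_j$ is constant, any choice will do. Since $n2^{-\rho L}<1$, the polynomial $f_{\rho+1}$ is a non-zero element of $\K_{\rho+1}$.

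View $f_j(G^{(j)})$ as a polynomial in $t_{j,0},\dots,t_{j,g}$. These indeterminates do not occur in $G^{(j+1)}$, so one of its coefficients is $f_{j+1}(G^{(j+1)})$. Downward induction on $j$ gives $f(G^{(1)})\ne0$.

Now apply this to $f_0=\mathrm{in}_{\mathbf1}f$, which is a non-zero homogeneous read-once determinant, and let $m$ be a schedule that works for $f_0$. At $u=z^m$, the vector $\Gamma/v$ is a non-zero scalar multiple of $G[m]$. Hence $f_0(\Gamma/v)\neq0$. This is the coefficient of $v^{\deg f_0}$ in $f(\Gamma)$, so $f(\Gamma)\ne0$. The degree of $f(\Gamma)$ in the $k$th indeterminate is at most $nD_k$. The final substitution thus sends distinct monomials to distinct powers of $z$, and the result is non-zero. The factor $v$ ensures that $z$ divides each $p_i^{(n)}$.

It remains to bound $\prod_k(nD_k+1)$. Note that $\rho=O((\log n)/L)$ and $\rho g=O(L)$.
\begin{itemize}
\item The $\rho$ indeterminates $s_j$ each contribute $n^{O(1)}2^{O(L^2)}$, for a total of $n^{O(L)}$.
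\item The $\rho(g+1)$ indeterminates $t_{j,l}$ each contribute $n^{O(1)}$, again for a total of $n^{O(L)}$.
\item There are $n^{O(L)}$ schedules, so $z$, $u$ and $v$ together contribute $n^{O(L)}$.
\end{itemize}
All integer coefficients have $n^{O(L)}$ bits. So expanding $\Gamma$ in full takes time $n^{O(L)}$.\epf

\subsection{Strongly universal design}
We next remove the need to know $n$. Labels are grouped into blocks of doubly exponential size, and each block uses its own scale of delays.

\medskip\noindent{\bf USI (Universal Shift and Isolate) Code:}
\begin{itemize}
\item Let $n_0=0$, and $n_j=2^{2^j}$ for $j\ge1$. Let $\Delta_j$ be the largest degree in {\bf SI($n_j$)}. Put $B_1=1$ and $B_{j+1}=B_j(n_j\Delta_j+1)$.
\item For $n_{j-1}<i\le n_j$, define $p_i(z)=p_i^{(n_j)}(z^{B_j})$.
\item The local coding coefficient with label $i$ is $p_i(z)\bmod2$.
\end{itemize}

\begin{theorem}\label{thm:seq}
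For $i\ge4$, the polynomial $p_i$ has degree $i^{O(L(i))}$ and can be computed in time $i^{O(L(i))}$. No non-zero read-once determinant, in any number of variables and over any field, vanishes under the substitution $x_i=p_i(z)$.
\end{theorem}
\pf Substitute $p^{(n_j)}_i(z_j)$ for the variables of block $j$, one block at a time, using a separate indeterminate $z_j$ for each block. Before each substitution, the polynomial is a non-zero read-once determinant in the variables of that block, over the field generated by all the other indeterminates. By Theorem~\ref{thm:main} it stays non-zero. The final polynomial has degree at most $n_j\Delta_j$ in $z_j$, so it stays non-zero under $z_j=z^{B_j}$.

For $i$ in block $j$ we have $\deg p_i<B_{j+1}$, and
\[
\log B_{j+1}=\sum_{j'\le j}O\big(2^{3j'/2}\sqrt{j'}\big)=O\big(2^{3j/2}\sqrt j\big).
\]
Since $2^j\le2\log i$, this is $O(L(i)\log i)$.\epf

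\begin{theorem}\label{thm:code}
Under {\bf USI}, in every network and for every set $T$ of edges, the rank of the transfer matrix to $T$ equals the maximum number of edge-disjoint paths from the input edges to $T$. In particular, every sink with min-cut at least $R$ decodes with zero error.
\end{theorem}
\pf The cut-set bound shows that the rank is at most the number of paths. For the converse, take edge-disjoint paths from a set $A$ of input edges to a set $T'\subseteq T$. Let $B$ be the matrix $(\beta_{e,e'})$, indexed by all edges. The transfer matrix from $A$ to $T'$ is the corresponding submatrix of $(\mathrm{Id}-B)^{-1}$~\cite{KM}. By Jacobi's identity its determinant is $\pm f/\det(\mathrm{Id}-B)$, where $f$ is the minor of $\mathrm{Id}-B$ obtained by deleting rows $T'$ and columns $A$.

With the local coefficients as variables, $f$ is a read-once determinant. It is non-zero, because routing along the paths makes $B$ nilpotent and the transfer matrix a permutation matrix. By Theorem~\ref{thm:seq} it is still non-zero under {\bf USI}. Finally, $\det(\mathrm{Id}-B)$ has constant term $1$, since $z$ divides every $p_i$. So the streams are well defined even if the network has cycles.\epf

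\subsection{Robustness}
A coefficient depends only on its own label, and Theorem~\ref{thm:code} holds for all networks and all rates at once. When nodes or links join or leave, the remaining coefficients therefore need no change, provided that labels stay distinct. The proof also does not require the input edges to enter at one node, so it covers multi-source multicast.

\section{Implementation issues}
Table~\ref{tab} compares zero-error universal codes over $\F_2(z)$ by filter degree, the measure of complexity used in~\cite{HJVX}. All bounds are in terms of the largest label $n$. If node IDs are polynomial in the network size, then so is $n$. If IDs are assigned on the fly as in~\cite{HJVX}, they can be exponentially large, and this affects every row of the table.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
Code & Rates & Filter degree\\
\hline
{\bf C3-P0}~\cite{HJVX} & all & $2^{n}$\\
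\hline
From the isolating weights of~\cite{FGT,GT} & all & $n^{O(\log n)}$\\
\hline
{\bf USI} & all & $n^{O(\sqrt{\log n\log\log n})}$\\
\hline
\end{tabular}
\caption{Zero-error universal codes whose coefficients depend only on their labels.}
\label{tab}
\end{table}

A sink learns its transfer matrix from packet headers, as in~\cite{HKMKE,HJVX}. Neither the header length nor the decoding delay grows with the packet length, so the rate loss vanishes asymptotically.

The polynomials $p_i$ are also useful outside network coding. Place $p_1,\dots,p_n$ in the $n$ non-zero positions of any zero pattern. By Theorem~\ref{thm:seq}, every submatrix then has its generic rank. This gives a deterministic representation of the associated transversal matroid over $\F(z)$, for any field $\F$, in time $n^{O(L(n))}$.

\section{Discussion}\label{sec:disc}
We have shown that black-box identity testing of read-once determinants, and with it universal zero-error convolutional network coding, can be done in every characteristic with exponent $O(\sqrt{\log n\log\log n})$ in place of $O(\log n)$.

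Whether polynomial complexity is possible remains open. Our loss comes from Lemma~\ref{lem:step}, which multiplies the degree by a power of $\lambda$ at each step. If a constant factor sufficed, then $O(\log n)$ steps would give a $2n$-faithful point of polynomial degree. Such a point preserves the rank of every pencil exactly, and would give a hitting set of polynomial size.

\appendix
\subsection{Proof of Lemma~\ref{lem:design}}
We form a block Wronskian, show that the span of its column relations does not depend on $s$, and then count the zeros of its minors.

{\it The relations.} Let $u$ be a second indeterminate. For $m\ge1$, let $\cN_m$ be the $\K(s)$-space of vectors $c\in\K(s)[u]^I$, of degree less than $E$ in $u$, such that
\begin{equation}\label{eq:rel}
\sum_{i\in I}c_i(s,\gamma^js)\,e_i(\gamma^js)=0\qquad\text{for all }e\in W\text{ and }0\le j<m .
\end{equation}
Let $\Lambda_m$ be the span of $\cN_m$ over $\K(s,u)$. These spaces decrease with $m$ and have dimension at most $n$. So we can fix $m$ with $J\le m\le J+n$ and $\Lambda_{m+1}=\Lambda_m$.

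Let $\sigma$ be the automorphism of $\K(s,u)$ that sends $s$ to $\gamma s$ and fixes $u$. Applying $\sigma$ to equation number $j$ for $c$ gives equation number $j+1$ for $\sigma c$. Hence $\cN_{m+1}=\cN_m\cap\sigma\cN_m$. It follows that $\Lambda_m\subseteq\sigma\Lambda_m$, and equality holds because the dimensions agree.

The reduced echelon basis of $\Lambda_m$ is unique, so it is fixed by $\sigma$. Since $\gamma$ has infinite order, the fixed field of $\sigma$ is $\K(u)$. Therefore $\Lambda_m$ is spanned by a subspace $\Lambda\subseteq\K(u)^I$. Let $I'$ be the set of $i$ for which the $i$th unit vector is not in $\Lambda$.

{\it Proof of (a).} Let $k=\dim\Lambda$, and let $r$ be the rank of the pairing between $\Lambda$ and the vectors $e(u)$, $e\in W$. Choose $k$ vectors of $\cN_m$ that form a basis of $\Lambda_m$, and take a non-zero $k\times k$ minor of them. Its degree in $u$ is at most $kE$.

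Fix $j<m$. The substitution $u\mapsto\gamma^js$ is an isomorphism from $\K(u)$ to $\K(s)$. The chosen vectors are orthogonal to a polynomial basis of $\Lambda^\perp$, and this persists under the substitution. So their values at $u=\gamma^js$ lie in the image of $\Lambda$. By (\ref{eq:rel}), these values are also orthogonal to all $e(\gamma^js)$, so they lie in a space of dimension $k-r$. By (V), the minor vanishes to order at least $r$ at each of the $m$ distinct points $u=\gamma^js$. Hence $r\le kE/m\le|I|E/J$.

The unit vectors with $i\notin I'$ lie in $\Lambda$. So, on $W$, all the coordinates outside $I'$ are fixed $\K(s)$-linear combinations of at most $r$ of them. Setting those to zero imposes at most $dr$ linear conditions over $\K$. This proves (a).

{\it Proof of (b).} Let $\mathcal A$ be the $\K$-space of vectors in $\K[u]^I$ of degree less than $E$. Choose $\K$-bases of $\mathcal A$ and $W$. Form the matrix whose entry in row $(e,j)$ and column $c$ is $\sum_ic_i(\gamma^js)e_i(\gamma^js)$, for $0\le j<m$. Its entries are polynomials of degree less than $d+E$, and its kernel over $\K(s)$ is $\cN_m$. Let $\tau$ be its rank.

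The polynomial vectors in $X^\perp$ of degree less than $E$, written in the variable $u$, lie in this kernel. So (D1) and (D3) give
\[
\tau\le E\dim X+\deg X .
\]
Let $\phi$ be the greatest common divisor of the $\tau\times\tau$ minors. It is non-zero, has degree at most $\tau(d+E)$, and does not depend on the chosen basis of $\mathcal A$.

Put $\mathcal A'=\mathcal A\cap\Lambda$. Orthogonality to $\Lambda^\perp$ is a system of linear equations over $\K$ on the coefficients of the powers of $u$. Hence $\cN_m$ lies in the $\K(s)$-span of $\mathcal A'$.

Fix $i\in I'\cap G$. Let $\mathcal A_i$ be spanned by the $i$th unit vector multiplied by $u^lg_i(u)$, for $0\le l<E-\Delta$. Since $i\in I'$, we have $\mathcal A_i\cap\mathcal A'=0$. Choose a basis of $\mathcal A$ that contains bases of $\mathcal A'$ and of $\mathcal A_i$. All dependencies among columns then involve only columns from $\mathcal A'$. So every non-zero $\tau\times\tau$ minor uses all $E-\Delta$ columns from $\mathcal A_i$.

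Since $w_i\mid g_ie_i$, each of these columns vanishes at $s=\gamma^{iN+l}$ for $0\le l\le N-m$. Thus $\phi$ vanishes to order at least $E-\Delta$ at each of these points, of which there are at least $N-J-n$. Different values of $i$ give different points. Therefore
\[
|I'\cap G|\,(E-\Delta)(N-J-n)\le\deg\phi\le(E\dim X+\deg X)(d+E).
\]
\epf

\end{document}
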